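# A linear comparison between immersion and embedding dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $n$-polyhedron or a closed smooth $n$-manifold that immerses in $\mathbb R^{2n-d}$ embeds in $\mathbb R^{2n-\ell}$ whenever $d\ge 9\ell+15$. An analogous result turns regular homotopies into isotopies. No connectivity assumptions are made. As a consequence, *every stably parallelizable closed $n$-manifold embeds in $\mathbb R^m$ for $m\ge\frac{17}{9}n+3$, and every closed $n$-manifold embeds in $\mathbb R^m$ for $m\ge 2n-\frac19b(n)+3$,* where $b(n)$ is the binary digit sum of $n$. The deleted product obstruction is shown to vanish by splitting the Tate construction of a filtered sphere spectrum.

## 1. Introduction and main results

Two classical questions about a space $N$ are whether it embeds in a given $\mathbb R^m$, and whether two given embeddings are isotopic. For surveys see [Gi71, Sk07, Co22]. The local analogues, about immersions and regular homotopies, are much better understood. We show that the local answers control the global ones, up to a bounded factor in the distance from the stable range.

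Throughout, $N$ is either a compact $n$-polyhedron, and we work in the PL category, or a closed smooth $n$-manifold, and we work in the smooth category. A PL *immersion* is a locally injective PL map. A *regular homotopy* is a level-preserving immersion $N\times I\to\mathbb R^m\times I$.

Let $\Delta\subset N\times N$ be the diagonal. The group $C_2$ of order two acts on the *deleted product* $\widetilde N=N\times N-\Delta$ by exchanging the factors, and on spheres antipodally. The *$\alpha$-invariant* of an embedding $f:N\to\mathbb R^m$ is the equivariant homotopy class of
$$\widetilde f:\widetilde N\to S^{m-1},\qquad \widetilde f(x,y)=\frac{fx-fy}{|fx-fy|}.$$

**Haefliger–Weber Theorem** [Ha62, We67; Sk07, Theorem 5.4]. *If $2m\ge3n+3$ and there is an equivariant map $\widetilde N\to S^{m-1}$, then $N$ embeds in $\mathbb R^m$. If $2m\ge3n+4$, then embeddings $N\to\mathbb R^m$ with equal $\alpha$-invariants are isotopic.*

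This criterion is complete, but it is hard to evaluate unless $m$ is close to $2n$ or $N$ is special. The classical general results are as follows.

**Embedding Theorem.** *(a) Every $n$-polyhedron embeds in $\mathbb R^{2n+1}$, and every $n$-manifold embeds in $\mathbb R^{2n}$ [Sk07, §2].*

*(b) For $n>4$ an $n$-manifold embeds in $\mathbb R^{2n-1}$, unless it is non-orientable and $n$ is a power of two [HH63].*

*(c) For $n\ge 2k+3$ a $k$-connected $n$-manifold embeds in $\mathbb R^{2n-k}$ [Sk07, Theorem 2.6].*

Embeddings in $\mathbb R^{2n-2}$ are studied in [Ba75, Th76]. Results in much lower dimensions assume high connectivity [Sa65, Sk02, Sk07'], exclude 2-torsion in homology [Re71], or treat particular manifolds.

Much more has long been expected. A conjecture usually attributed to Hirsch says that parallelizable $n$-manifolds embed in dimension about $3n/2$, cf. [Sa65, Re90]. The *embedding conjecture* says that every $n$-manifold embeds in $\mathbb R^{2n-b(n)+1}$, where $b(n)$ is the number of ones in the binary expansion of $n$ [Sk07, §2]. It is known up to cobordism [Br71].

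The corresponding statements for immersions are theorems. A stably parallelizable $n$-manifold immerses in $\mathbb R^{n+1}$ [Hi59], and for $n>1$ every $n$-manifold immerses in $\mathbb R^{2n-b(n)}$ [Co85]. Our main result transfers a fixed proportion of any such gain to embeddings.

**New Embedding Theorem.** *Let $\ell\ge0$ and $d\ge9\ell+15$. If $N$ immerses in $\mathbb R^{2n-d}$, then $N$ embeds in $\mathbb R^{2n-\ell}$.*

**Corollary.** *(a) Every stably parallelizable $n$-manifold embeds in $\mathbb R^m$ for $m\ge\frac{17}9n+3$.*

*(b) Every $n$-manifold embeds in $\mathbb R^m$ for $m\ge 2n-\frac19 b(n)+3$.*

Indeed, an immersion in $\mathbb R^{2n-d}$ gives an embedding in $\mathbb R^m$ for each $m\ge2n-(d-23)/9$; for $d<15$ this is general position. Take $d=n-1$ in (a) and $d=b(n)$ in (b).

As far as we know, no bound $cn+O(1)$ with $c<2$ was available for parallelizable manifolds. Part (b) gives the right order of magnitude for the gain over $2n$ in every dimension, since a suitable product of projective spaces does not embed in $\mathbb R^{2n-b(n)}$ [Sk07, §2]. Some loss in the theorem is unavoidable, because the immersion and embedding dimensions of a parallelizable manifold can differ arbitrarily much [HS63].

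The corresponding result on isotopy is the following.

**New Isotopy Theorem.** *Let $\ell\ge0$ and $d\ge9\ell+15$. Regularly homotopic embeddings $N\to\mathbb R^{2n+1-d}$ become isotopic in $\mathbb R^{2n+1-\ell}$.*

Both theorems follow from a local-to-global property of the deleted product.

**Deleted Product Theorem.** *Let $\ell\ge0$ and $9\ell+15\le d\le n+1$. Let $U$ be an invariant neighborhood of $\Delta$ in $N\times N$.*

*(a) If there is an equivariant map $U-\Delta\to S^{2n-d-1}$, then there is an equivariant map $\widetilde N\to S^{2n-\ell-1}$.*

*(b) If two equivariant maps $\widetilde N\to S^{2n-d}$ are equivariantly homotopic on $U-\Delta$, then they are equivariantly homotopic as maps $\widetilde N\to S^{2n-\ell}$.*

We do not reach the constants predicted by the two conjectures above. The following would give Hirsch's bound asymptotically.

**Conjecture.** *For each $\varepsilon>0$ there is $C$ such that $9\ell+15$ can be replaced by $(2+\varepsilon)\ell+C$ in these theorems.*

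**Earlier ideas used in the proof.** The passage from equivariant maps to stable cohomotopy is standard [CJ98]. Stolz [St89] used Adams filtration to make an Euler class vanish. Our filtration of the sphere spectrum is a version of May's filtration [Ma66].

The Splitting Theorem of §2 is a filtered relative of Lin's theorem [Li80], which we do not use. The ideas of deriving such statements from topological Hochschild homology, and of examining the Frobenius on an associated graded ring, are taken from Hahn and Wilson [HW21, HW22]. The role of the free $E_2$-algebra is suggested by Mahowald's work on $\Omega^2S^3$ [Ma77].

## 2. Proofs

**Reduction to stable homotopy theory.**

Denote by $\mathbb S$ the sphere spectrum and by $H$ the mod 2 Eilenberg–Mac Lane spectrum. Homology has coefficients in $\mathbb F_2$. A spectrum *lives in* a set of degrees if its other homotopy groups vanish. It is *connective* if it lives in degrees $\ge0$. For structured ring spectra and their modules we follow [Lu17].

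A *$C_2$-spectrum* means a spectrum with an action of $C_2$. On $E\wedge E$ the action exchanges the factors, and other unspecified actions are trivial. Let $\sigma$ be the sign representation and $a:S^0\to S^\sigma$ the inclusion. Put
$$P_k(X)=(S^{k\sigma}\wedge X)_{hC_2}.$$
Then $a$ induces maps $a:P_k(X)\to P_{k+1}(X)$. If $X$ lives in degrees $\ge c$, then $P_k(X)$ lives in degrees $\ge k+c$.

The map $a$ induces equivalences on Tate constructions. Hence there are natural cofibre sequences, compatible with $a$,
$$P_k(X)\to(S^{k\sigma}\wedge X)^{hC_2}\to X^{tC_2}\overset{\partial}\to\Sigma P_k(X).$$
They show that

$(*)$ *if $X$ lives in degrees $<M$ and $t-k\ge M$, then $\partial:\pi_{t+1}X^{tC_2}\to\pi_tP_k(X)$ is onto.*

A $C_2$-spectrum $Z$ is *finite free* if it is built from finitely many cells $\Sigma^i(C_2)_+$. In this case $(Z\wedge X)^{tC_2}=0$ for every $X$.

**Euler Class Theorem.** *Let $E$ be a finite connective spectrum, $Z$ a connective finite free $C_2$-spectrum, and $f:E\wedge E\to Z$ an equivariant map. If $\ell\ge0$ and $9\ell+15\le d\le2t$, then the map*
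$$a^{d-\ell}f_*:\pi_tP_{t-d}(E\wedge E)\to\pi_tP_{t-\ell}(Z)$$
*is zero.*

This is proved in the last subsection.

*Proof of the Deleted Product Theorem.* For a finite $C_2$-complex $X$ put $h^m_j(X)=\pi_jP_m(D(X_+))$, where $D$ denotes the Spanier–Whitehead dual. These groups have Mayer–Vietoris sequences.

If the action on $X$ is free, then $h^m_j(X)=\pi_jF(X_+,S^{m\sigma})^{hC_2}$, where $F$ is the function spectrum. In this case $a^m$ defines the *Euler class* $e_m\in h^m_0(X)$. An equivariant map $X\to S^{m-1}$ gives a null-homotopy of $e_m$. So two such maps have a *difference class* in $h^m_1(X)$, which vanishes if they are equivariantly homotopic. Passing from $m$ to $m+1$ multiplies both classes by $a$.

The stabilization map $S^{m-1}\to\Omega^\infty\Sigma^\infty S^{m-1}$ is $(2m-3)$-connected. So for $\dim X<2m-3$ obstruction theory gives the following two facts, cf. [CJ98]. An equivariant map $X\to S^{m-1}$ exists if $e_m=0$. Two such maps are equivariantly homotopic if their difference class is zero.

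Shrink $U$ to an invariant regular neighborhood of $\Delta$, and let $B$ be the closure of its complement. Then $B$ is a finite free $C_2$-complex of dimension at most $2n$, and is an equivariant deformation retract of $\widetilde N$.

Let $j=0$ in case (a) and $j=1$ in case (b). Put $m_0=2n+j-d$ and $m=2n+j-\ell$. Let $z\in h^{m_0}_j(B)$ be the Euler class in case (a) and the difference class in case (b). By hypothesis $z$ vanishes on $B\cap U$. By Mayer–Vietoris, $z$ is the restriction of a class in $h^{m_0}_j(N\times N)$.

Take
$$E=\Sigma^nD(N_+),\qquad Z=S^{n+n\sigma}\wedge D(B_+),\qquad t=n+j.$$
Both $E$ and $Z$ are connective, and $Z$ is finite free. Restriction to $B$ gives an equivariant map
$$f:E\wedge E=S^{n+n\sigma}\wedge D((N\times N)_+)\to Z.$$
We have
$$h^{m_0}_j(N\times N)=\pi_tP_{t-d}(E\wedge E)\quad\text{and}\quad h^m_j(B)=\pi_tP_{t-\ell}(Z).$$
So $a^{m-m_0}z=0$ by the Euler Class Theorem. Since $2n<2m-3$, the result follows. $\square$

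*Proof of the New Embedding and Isotopy Theorems.* For dimension reasons $d\le n+1$. By compactness, the formula for $\widetilde f$ makes sense on some $U-\Delta$ when $f$ is an immersion. One $U$ serves for all stages of a regular homotopy. So the Deleted Product Theorem applies. Since $n\ge 9\ell+14\ge2\ell+3$, so does the Haefliger–Weber Theorem. $\square$

**Filtered spectra and the Frobenius.**

A *filtered spectrum* $X$ is a sequence $\dots\to F^2X\to F^1X\to F^0X$. We put $F^iX=F^0X$ for $i<0$, and write
$$|X|=F^0X,\qquad \operatorname{gr}^iX=F^iX/F^{i+1}X,\qquad X/F^L=F^0X/F^LX .$$
The index $i$ is called the *weight*. The symbol $\otimes$ denotes Day convolution. The functors $|\cdot|$ and $\operatorname{gr}$ are symmetric monoidal and preserve colimits.

Define the *shift*, the *double* and the *truncation* of $X$ by
$$F^iX(j)=F^{i-j}X,\qquad F^iX^{(2)}=F^{\lceil i/2\rceil}X,\qquad F^iX_{<L}=F^iX/F^{\max(i,L)}X.$$
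Doubling is symmetric monoidal, and a truncation of a module is a module. Tate constructions are applied to each $F^i$ separately.

The Tate diagonal [NS18, §§III.1, III.3] gives a lax symmetric monoidal transformation $X^{(2)}\to(X\otimes X)^{tC_2}$; see also [AMMN22, Appendix A]. For a filtered $E_\infty$-ring $\mathcal R$, its composition with the multiplication is a map of filtered $E_\infty$-rings
$$\varphi:\mathcal R^{(2)}\to\mathcal R^{tC_2},$$
called the *Frobenius*. Below $\mathcal R^{(2)}$ always acts on Tate constructions through $\varphi$.

Call an $\mathcal R$-module *cellular* if it is built by finitely many extensions from the modules $\Sigma^j\mathcal R(j)$, $j\ge0$. Thus the weight of each cell equals its dimension.

**Frobenius Lemma.** *For a cellular $\mathcal R$-module $\mathcal E$ and any $\mathcal R$-module $\mathcal M$ there is an equivalence of filtered spectra*
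$$\mathcal E^{(2)}\otimes_{\mathcal R^{(2)}}\mathcal M^{tC_2}\simeq(\mathcal E\otimes_{\mathcal R}\mathcal E\otimes_{\mathcal R}\mathcal M)^{tC_2}.$$

*Proof.* The Tate diagonal gives a natural map from left to right. Both sides are exact in $\mathcal E$. On the right this holds because the cross terms of the tensor square are induced $C_2$-spectra, cf. [NS18, Proposition III.1.1]. For $\mathcal E=\mathcal R(j)$ the map is the identity of $\mathcal M^{tC_2}(2j)$. $\square$

**A filtration of the sphere spectrum.**

We use two known computations. Denote by $Q_1$ the Dyer–Lashof operation that takes degree $e$ to degree $2e+1$. On the cohomology of a cosimplicial commutative $\mathbb F_2$-algebra it is the operation $Sq^{s-1}:H^s\to H^{2s-1}$. The operation $Sq^0$ on this cohomology is induced by termwise squaring.

*Bökstedt's theorem* [Bö85]: $\pi_*THH(\mathbb F_2)$ is a polynomial algebra on one class of degree 2.

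*Priddy's theorem* [Pr73]: let $V^\bullet$ be a cosimplicial $\mathbb F_2$-vector space whose cohomology has a basis consisting of one class $\iota$ of degree 2. Then the cohomology of the symmetric algebra $\operatorname{Sym}V^\bullet$ is a polynomial algebra on the classes $(Sq^0)^iQ_1^j\iota$, $i,j\ge0$.

Recall that $\pi_*H^{tC_2}=\mathbb F_2[u^{\pm1}]$, where $u$ has degree 1. Let $I$ be the fibre of $\mathbb S\to H$.

**Filtration Lemma.** *There is a filtered $E_\infty$-ring $\mathcal S$ with the following properties. Put $\mathcal T=\mathcal S^{tC_2}$ and $\Lambda=\pi_*\operatorname{gr}\mathcal S$. Define the* height *of a homogeneous element of $\Lambda$ as its weight minus its degree.*

*(a) We have $|\mathcal S|=\mathbb S^\wedge_2$, $\operatorname{gr}^0\mathcal S=H$ and $\mathcal S/F^4=H\mathbb Z/4$. The algebra $\Lambda$ is polynomial on classes $x_{ij}$, $i,j\ge0$, of weight $2^{i+j+1}$ and height $2^j+1$. Moreover, $x_{0j}=Q_1^jx_{00}$.*

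*(b) We have $\pi_*\operatorname{gr}\mathcal T=\Lambda[u^{\pm1}]$. If $u$ is given height $0$, then*
$$\varphi(x_{ij})=x_{i+1,j}\,u^{-2^{i+j+1}}+\text{terms of greater height}.$$

*(c) For each $p\ge1$ there is a map of $\mathcal S$-modules $\mathcal S\to\mathcal A$ such that $|\mathcal A|\simeq\mathbb S/I^{\wedge p}$ under $\mathbb S$, and $F^i\mathcal A$ lives in degrees $\ge i/2-p+1$ for each $i$.*

*(d) For each finite connective spectrum $E$ there is a cellular $\mathcal S$-module $\mathcal E$ such that $|\mathcal E|\simeq E\wedge|\mathcal S|$ as $|\mathcal S|$-modules.*

By (a), $\operatorname{gr}^i\mathcal S$ vanishes for odd $i$ and lives in degrees $[0,i]$. For $i>0$ it lives in degrees $\le i-2$.

*Proof of (a).* For a finite connected graph $K$ let $R(K)$ be the tensor of $H$ with $K$ in the category of $E_\infty$-rings. If $K$ is a wedge of $r$ circles, then $R(K)$ is the $r$-th tensor power of $THH(\mathbb F_2)$ over $H$. So $\pi_*R(K)=\operatorname{Sym}\pi_2R(K)$ by Bökstedt's theorem.

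As a functor of the free group $\pi_1K$, the group $\pi_2R(K)$ takes $\mathbb Z$ to $\mathbb F_2$ and free products to direct sums. Hence it is naturally $H_1(K)$. Inner automorphisms act trivially on $H_1$, so this identification is natural for unpointed maps as well.

Let $[c]=\{0,\dots,c\}$ be a discrete space. The joins $[c]*[c']$ form a bicosimplicial graph. Define
$$F^i\mathcal R^c=\operatorname{Tot}\ \tau_{\ge i}R([c]*[\bullet]),\qquad\mathcal S=\operatorname{Tot}\mathcal R^\bullet,$$
where $\tau_{\ge i}$ is the Whitehead tower. These are filtered $E_\infty$-rings. They are complete, i.e. $\lim_iF^i=0$.

The cosimplicial ring $R([c]*[\bullet])$ is the Amitsur complex of the multiplication $H^{\wedge(c+1)}\to H$. The fibre of this map lives in degrees $\ge1$. Hence $|\mathcal R^c|=H^{\wedge(c+1)}$. So $|\mathcal S|=\mathbb S_2^\wedge$ by convergence of the Adams resolution.

Put $V^{c,c'}=H_1([c]*[c'])=\widetilde H_0[c]\otimes\widetilde H_0[c']$. The normalized complex of $\widetilde H_0[\bullet]$ is $\mathbb F_2$ in degree 1. So the diagonal $V^\bullet$ of $V^{\bullet,\bullet}$ has cohomology $\mathbb F_2$ in degree 2. We obtain
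$$\pi_{2r-s}\operatorname{gr}^{2r}\mathcal S=H^s(\operatorname{Sym}^rV^\bullet),$$
and the odd graded pieces vanish. Thus height is cosimplicial degree.

Up to the even suspensions $\Sigma^{2r}$, the $E_\infty$-algebra $\operatorname{gr}\mathcal S$ over $H$ is the cochain algebra of $\operatorname{Sym}V^\bullet$. Priddy's theorem now gives the generators $x_{ij}=(Sq^0)^iQ_1^j\iota$.

Each $\operatorname{gr}^i\mathcal S$ is connective and has finite homotopy groups. By completeness $F^4\mathcal S$ is connective. So $\pi_0(\mathcal S/F^4)$ is a quotient of the 2-adic integers. Since $\operatorname{gr}^0\mathcal S=\operatorname{gr}^2\mathcal S=H$, we obtain $\mathcal S/F^4=H\mathbb Z/4$. $\square$

*Proof of (b).* Each $\operatorname{gr}^i\mathcal S$ is a finite $H$-module with trivial action. This gives $\pi_*\operatorname{gr}\mathcal T=\Lambda[u^{\pm1}]$.

The totalization that computes $\operatorname{gr}^i\mathcal S$ is finite, so it commutes with the Tate construction. The resulting filtration of $\Lambda[u^{\pm1}]$ is the filtration by height.

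On each cosimplicial term the Frobenius takes a class $x$ of degree and weight $i$ to $x^2u^{-i}$. This follows by naturality from the Tate diagonal of $S^i$. So, modulo terms of greater height, $\varphi$ is $u^{-i}Sq^0$ in weight $i$. $\square$

*Proof of (c).* For fixed $c$ the normalized complex of $\operatorname{Sym}^rV^{c,\bullet}$ vanishes above degree $r$. So $\operatorname{gr}^{2r}\mathcal R^c$ lives in degrees $\ge r$. Hence $F^i\mathcal R^c$ lives in degrees $\ge i/2$.

The partial totalization $\mathcal A=\operatorname{Tot}_{p-1}\mathcal R^\bullet$ therefore satisfies the required estimate. We have $|\mathcal A|=\operatorname{Tot}_{p-1}H^{\wedge(\bullet+1)}\simeq\mathbb S/I^{\wedge p}$ by [MNN17, Proposition 2.14]. $\square$

*Proof of (d).* The module $E\wedge\mathbb S^\wedge_2$ has a finite cell structure over $\mathbb S^\wedge_2$ in which every attaching map has zero mod 2 Hurewicz image. Suppose that its $(j-1)$-skeleton is $|\mathcal E'|$, where $\mathcal E'$ is cellular with cells of dimension $<j$.

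We have $F^j(H\otimes_{\mathcal S}\mathcal E')=0$, so the Hurewicz map factors through a map $\mathcal E'/F^j\to H\wedge|\mathcal E'|$. The fibre of the latter is built from spectra $\Sigma^e\operatorname{gr}^i\mathcal S$ with $i>0$ and $e+i<j$. So it lives in degrees $\le j-3$.

Hence the attaching maps of the $j$-cells vanish in $\pi_{j-1}(\mathcal E'/F^j)$. They therefore lift to $\pi_{j-1}F^j\mathcal E'$. Attach cells $\Sigma^j\mathcal S(j)$ along these lifts, and continue by induction. $\square$

**The Splitting Theorem.**

This is the main step. It decomposes $\mathcal T$, as a filtered module over the Frobenius, into summands indexed by the powers of $u$.

**Splitting Theorem.** *There are filtered spectra $J_w$, $w\ge0$, and maps $J_w\to\mathcal T$ with the following properties.*

*(a) The spectrum $\operatorname{gr}^iJ_w$ is zero for odd $i$. For even $i$ it is finite, with cells of dimensions in $[w-i/2,\,w]$.*

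*(b) Let $\mathcal C$ be the cofibre of the induced map of $\mathcal S^{(2)}$-modules*
$$\bigvee_{w\ge0}\mathcal S^{(2)}\otimes J_w\to\mathcal T .$$
*Then $\operatorname{gr}^i\mathcal C$ lives in degrees $<i/2$.*

*Construction of $J_w$ and proof of (a).* Let $h\in\pi_0F^1\mathcal T=\pi_0F^2\mathcal T$ be the boundary of $u\in\pi_1\operatorname{gr}^0\mathcal T$. The class $u$ provides a null-homotopy of the image of $h$ in $F^0\mathcal T$.

The map $\widehat H^{-1}(C_2;\mathbb Z/4)\to\widehat H^{-1}(C_2;\mathbb Z/2)$ is zero. So $u$ does not lift to $\mathcal T/F^4=(H\mathbb Z/4)^{tC_2}$. Hence the image of $h$ in $\pi_0\operatorname{gr}^2\mathcal T$ is the unique non-zero element $x_{00}$.

Let $\mathcal F$ be the free filtered $E_2$-algebra on $\mathbb S(2)$. Thus
$$\mathcal F=\bigvee_{r\ge0}(\Sigma^\infty_+\operatorname{Conf}_r)(2r),$$
where $\operatorname{Conf}_r$ is the space of $r$-element subsets of the plane. This space is homotopy equivalent to a finite complex of dimension at most $r$. By [CLM76, Part III],
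$$H_*\operatorname{gr}\mathcal F=\mathbb F_2[y_0,y_1,\dots],\qquad y_j=Q_1^jy_0 .$$
Here $y_j$ has weight $2^{j+1}$ and degree $2^j-1$. The class $h$ defines an $E_2$-map $\mathcal F\to\mathcal T$. This makes $\mathcal T$ an $E_1$-algebra in $\mathcal F$-modules.

In the category of such algebras, attach one cell to $\mathcal F$ along the composition $\mathbb S\to\mathbb S(2)\to\mathcal F$, and call the result $J$. In other words, $J$ is the pushout of the two maps to $\mathcal F$ from the free algebra on one generator of weight and degree 0, which send the generator to this composition and to zero. The null-homotopy provided by $u$ gives an algebra map $J\to\mathcal T$.

The map $\mathbb S\to\mathbb S(2)$ is zero on $\operatorname{gr}$. Hence $\operatorname{gr}J$ is the free $E_1$-algebra over $\operatorname{gr}\mathcal F$ on a class $v$ of weight 0 and degree 1:
$$\operatorname{gr}J=\bigvee_{q\ge0}\operatorname{gr}\mathcal F\cdot v^q .$$
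By construction $v$ is mapped to $u$.

Introduce an auxiliary grading in which the generator of $\mathcal F$ and the attached cell both have grade 1. It splits $J$ into a wedge of filtered spectra $J_w$. The non-zero graded pieces of $J_w$ are
$$\operatorname{gr}^{2r}J_w=\Sigma^{w-r}\Sigma^\infty_+\operatorname{Conf}_r,\qquad0\le r\le w.$$
This proves (a). $\square$

*Proof of (b).* Since $\mathcal T$ is an $E_\infty$-ring, $\mathcal S^{(2)}\otimes J\to\mathcal T$ is a ring map. Since $\operatorname{gr}\mathcal S$ is an $H$-algebra, the induced map on $\pi_*\operatorname{gr}$ is a ring map
$$\rho:\Lambda\otimes H_*\operatorname{gr}J\to\Lambda[u^{\pm1}].$$
In the source the weights of $\Lambda$ are doubled. The source has a basis of monomials $xyv^q$, where $x$ is a monomial in the $x_{ij}$, $y$ is a monomial in the $y_j$, and $q\ge0$.

We know that $\rho(v)=u$, and $\rho(x_{ij})$ is given by the Filtration Lemma (b). We claim that
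$$\rho(y_j)=x_{0j}+\text{terms of greater height}.$$

By freeness, the map $\operatorname{gr}\mathcal F\to\operatorname{gr}\mathcal T$ factors as
$$\operatorname{gr}\mathcal F\overset\theta\to\operatorname{gr}\mathcal S\to(\operatorname{gr}\mathcal S)^{tC_2}.$$
Here $\theta$ is the $E_2$-map that sends the generator to $x_{00}$, and the second map is the canonical one for the trivial action. The $H$-linear extension of $\theta$ takes $y_j$ to $Q_1^jx_{00}=x_{0j}$. However, $\rho$ uses the extension along $\varphi:H\to H^{tC_2}$ instead of the canonical map $H\to H^{tC_2}$. So we must compare the two extensions.

Let $i$ and $e$ be the weight and the degree of $y_j$. Split the $H$-module $\operatorname{gr}^i\mathcal S$ into copies of $\Sigma^cH$. The class $y_j$ comes from the $e$-skeleton of $\operatorname{gr}^i\mathcal F$. On this skeleton the components of $\theta$ with $c>e$ are null. The components with $c=e$ factor through a wedge of $e$-spheres. They give the same value for both extensions, because both maps $H\to H^{tC_2}$ are unital. The components with $c<e$ contribute only terms of greater height. This proves the claim.

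Thus, up to powers of $u$ and terms of greater height, $\rho$ takes the classes $x_{ij}$ and $y_j$ bijectively to the polynomial generators of $\Lambda$. In each weight $\Lambda$ is finite-dimensional. So by triangularity the elements $\rho(xy)u^q$, $q\in\mathbb Z$, form a basis of $\Lambda[u^{\pm1}]$.

Hence $\rho$ is injective, and its cokernel is spanned by the basis elements with $q<0$. A monomial $xy$ of weight $i$ in the source has degree at most $i/2$. So in weight $i$ the cokernel lies in degrees $<i/2$. $\square$

**Proof of the Euler Class Theorem.**

The next lemma says that a Tate class known to precision about $3L$ agrees, to precision $L$, with a class that is defined without truncating the factor $\mathcal E\otimes_{\mathcal S}\mathcal E$.

**Lifting Lemma.** *Let $L\ge4$ be even, and let $M=3L-6\le2t$. For a cellular $\mathcal S$-module $\mathcal E$ put*
$$Y=\mathcal E\otimes_{\mathcal S}\mathcal E\otimes_{\mathcal S}\mathcal S_{<L}.$$
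*Then for each $\xi\in\pi_{t+1}(Y/F^M)^{tC_2}$ there is $\eta\in\pi_{t+1}|Y|^{tC_2}$ such that $\xi$ and $\eta$ have the same image in $\pi_{t+1}(Y/F^L)^{tC_2}$.*

*Proof.* Put $W=t+2-L/2$, and define $\mathcal S^{(2)}$-modules
$$\mathcal M_+=\bigvee_{w\ge W}(\mathcal S^{(2)}\otimes J_w)_{<L},\qquad\mathcal M_-=\bigvee_{w<W}(\mathcal S^{(2)}\otimes J_w)_{<L}.$$
The Splitting Theorem gives a cofibre sequence $\mathcal M_+\vee\mathcal M_-\to\mathcal T_{<L}\to\mathcal C_{<L}$. The non-zero graded pieces of these modules have even weights $i\le L-2$.

The spectrum $\operatorname{gr}^i\mathcal S^{(2)}$ is an $H$-module living in degrees $[0,i/2]$. So by the Splitting Theorem (a), $\operatorname{gr}^i\mathcal M_+$ lives in degrees $\ge W-i/2$, and $\operatorname{gr}^i\mathcal M_-$ lives in degrees $\le W-1+i/2$.

Tensor the sequence with $\mathcal E^{(2)}$ over $\mathcal S^{(2)}$. By the Frobenius Lemma we obtain a cofibre sequence
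$$X_+\vee X_-\to Y^{tC_2}\to X_0 .$$
For any module $\mathcal M$, the module $\mathcal E^{(2)}\otimes_{\mathcal S^{(2)}}\mathcal M$ is built from finitely many modules $\Sigma^j\mathcal M(2j)$. Hence all these filtrations are finite, and

(1) $\operatorname{gr}^iX_0$ lives in degrees $<i/2$;

(2) $\operatorname{gr}^iX_-$ lives in degrees $\le W-1+i/2$;

(3) $\operatorname{gr}^iX_+$ lives in degrees $\ge W+i/2-L+2$.

For (3), note that $\Sigma^j\operatorname{gr}^{i'}\mathcal M_+$, with $i'=i-2j\le L-2$, lives in degrees $\ge j+W-i'/2=W+i/2-i'$.

By (1), $\pi_{t+1}(X_0/F^M)=0$. So $\xi$ is the image of $\xi_++\xi_-$ for some $\xi_\pm\in\pi_{t+1}(X_\pm/F^M)$.

By (2), $X_-/F^L$ lives in degrees $\le W-2+L/2=t$. So $\xi_-$ vanishes in $X_-/F^L$.

By (3), $F^MX_+$ lives in degrees $\ge W+M/2-L+2=t+1$. So $\xi_+$ lifts to $\pi_{t+1}|X_+|$. The image of this lift is the required $\eta$. $\square$

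**Vanishing Lemma.** *Let $Z$ be a connective $C_2$-spectrum of finite type, and let $t-k<2p-2$. If $z\in\pi_tP_k(Z)$ has Adams filtration at least $p$, i.e. vanishes in $\pi_t(P_k(Z)\wedge\mathbb S/I^{\wedge p})$, then $az=0$.*

*Proof.* Let $C$ be the cofibre of the composition $\mathbb S\to\Sigma^\infty(C_2)_+\to\mathbb S$ of the transfer and the collapse. The composition of the collapse with $a$ is null, so $a$ factors through $C$. Hence it suffices to show that $z$ vanishes in $P_k(Z\wedge C)$.

The underlying spectrum of $C$ is the mod 2 Moore spectrum. The attaching map is zero in mod 2 Borel cohomology, so the bottom class extends to some $c\in H^0(C_{hC_2})$. By Leray–Hirsch,
$$H^*P_k(Z\wedge C)=H^*P_k(Z)\otimes\langle c,Sq^1c\rangle.$$
So this module is free over the exterior algebra on $Sq^1$. It vanishes below degree $k$.

By Adams' vanishing theorem [Ad66, Theorem 2.1], the groups $\operatorname{Ext}^{s,t+s}$ of such a module over the Steenrod algebra are zero for $t-k<2s-2$. So the image of $z$ has infinite Adams filtration. The homotopy groups of $P_k(Z\wedge C)$ are finite 2-groups. Hence this image is zero. $\square$

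*Completion of the proof of the Euler Class Theorem.* Put
$$k=t-\ell-1,\qquad p=\Big\lfloor\frac{\ell+1}2\Big\rfloor+2,\qquad L=2(\ell+1+p),\qquad M=3L-6.$$
Then $t-k<2p-2$ and $M\le9\ell+15\le d\le2t$.

Take $\mathcal A$ and $\mathcal E$ from the Filtration Lemma (c) and (d). Let $Y$ be as in the Lifting Lemma, and put $Y'=\mathcal E\otimes_{\mathcal S}\mathcal E\otimes_{\mathcal S}\mathcal A_{<L}$. There is an equivariant filtered map $Y\to Y'$, and
$$|Y|=E\wedge E\wedge(\mathcal S/F^L),\qquad|Y'|=E\wedge E\wedge(\mathcal A/F^L).$$

Non-equivariantly, $\mathcal E\otimes_{\mathcal S}\mathcal E$ is cellular. So $\operatorname{gr}^iY$ lives in degrees $\le i$, and $Y/F^M$ lives in degrees $<M$. For the same reason $F^LY'$, like $F^L\mathcal A$, lives in degrees $\ge L/2-p+1=\ell+2$. Since $t-k=\ell+1$ and $Z$ is connective, it follows that both maps
$$\pi_tP_k(|Y'|)\to\pi_tP_k(Y'/F^L),\qquad\pi_tP_k(Z\wedge|\mathcal A|)\to\pi_tP_k\big(Z\wedge(\mathcal A/F^L)\big)\qquad(**)$$
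are injective.

Take any $\beta\in\pi_tP_{t-d}(E\wedge E)$, and put $\beta'=a^{d-\ell-1}\beta\in\pi_tP_k(E\wedge E)$. By $(*)$, the image of $\beta$ in $\pi_tP_{t-d}(Y/F^M)$ equals $\partial\xi$ for some $\xi\in\pi_{t+1}(Y/F^M)^{tC_2}$. Take $\eta$ given by the Lifting Lemma. Then $\beta'$ and $\partial\eta$ have the same image in $\pi_tP_k(Y/F^L)$, and hence in $\pi_tP_k(Y'/F^L)$.

By the injectivity of the first map in $(**)$, the image of $\beta'$ in $\pi_tP_k(|Y'|)$ lies in the image of $\partial$. Now apply
$$f\wedge\mathrm{id}:|Y'|\to Z\wedge(\mathcal A/F^L).$$
The Tate construction of the target is zero, because $Z$ is finite free. So $f_*\beta'$ vanishes in $\pi_tP_k(Z\wedge(\mathcal A/F^L))$.

By the injectivity of the second map in $(**)$, the class $f_*\beta'$ vanishes in $\pi_t(P_k(Z)\wedge\mathbb S/I^{\wedge p})$. Hence $a^{d-\ell}f_*\beta=af_*\beta'=0$ by the Vanishing Lemma. $\square$

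## References

[Ad66] J. F. Adams, *A periodicity theorem in homological algebra*, Proc. Cambridge Philos. Soc. 62 (1966), 365–377.

[AMMN22] B. Antieau, A. Mathew, M. Morrow and T. Nikolaus, *On the Beilinson fiber square*, Duke Math. J. 171 (2022), 3707–3806.

[Ba75] D. R. Bausum, *Embeddings and immersions of manifolds in Euclidean space*, Trans. Amer. Math. Soc. 213 (1975), 263–303.

[Bö85] M. Bökstedt, *The topological Hochschild homology of $\mathbb Z$ and $\mathbb Z/p$*, preprint, Bielefeld, 1985. For a published proof see A. Krause and T. Nikolaus, *Bökstedt periodicity and quotients of DVRs*, Compos. Math. 158 (2022).

[Br71] R. L. W. Brown, *Immersions and embeddings up to cobordism*, Canad. J. Math. 23 (1971), 1102–1115.

[CJ98] M. Crabb and I. James, *Fibrewise Homotopy Theory*, Springer, 1998.

[CLM76] F. R. Cohen, T. J. Lada and J. P. May, *The Homology of Iterated Loop Spaces*, Lecture Notes in Math. 533, Springer, 1976.

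[Co85] R. L. Cohen, *The immersion conjecture for differentiable manifolds*, Ann. of Math. 122 (1985), 237–328.

[Co22] R. L. Cohen, *Immersions of manifolds and homotopy theory*, lecture notes, Stanford, 2022.

[Gi71] S. Gitler, *Immersion and embedding of manifolds*, Proc. Sympos. Pure Math. 22 (1971), 87–96.

[Ha62] A. Haefliger, *Plongements différentiables dans le domaine stable*, Comment. Math. Helv. 37 (1962/63), 155–176.

[HH63] A. Haefliger and M. W. Hirsch, *On the existence and classification of differentiable embeddings*, Topology 2 (1963), 129–135.

[Hi59] M. W. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959), 242–276.

[HS63] W. C. Hsiang and R. H. Szczarba, *On the embeddability and nonembeddability of certain parallelizable manifolds*, Bull. Amer. Math. Soc. 69 (1963), 534–536.

[HW21] J. Hahn and D. Wilson, *Real topological Hochschild homology and the Segal conjecture*, Adv. Math. 387 (2021); arXiv:1911.05687.

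[HW22] J. Hahn and D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022), 1277–1351.

[Li80] W. H. Lin, *On conjectures of Mahowald, Segal and Sullivan*, Math. Proc. Cambridge Philos. Soc. 87 (1980), 449–458.

[Lu17] J. Lurie, *Higher Algebra*, 2017.

[Ma66] J. P. May, *The cohomology of restricted Lie algebras and of Hopf algebras*, J. Algebra 3 (1966), 123–146.

[Ma77] M. Mahowald, *A new infinite family in ${}_2\pi_*^s$*, Topology 16 (1977), 249–256.

[MNN17] A. Mathew, N. Naumann and J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. 305 (2017), 994–1084.

[NS18] T. Nikolaus and P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018), 203–409.

[Pr73] S. Priddy, *Mod $p$ right derived functor algebras of the symmetric algebra functor*, J. Pure Appl. Algebra 3 (1973), 337–356.

[Re71] E. Rees, *Embedding odd torsion manifolds*, Bull. London Math. Soc. 3 (1971), 356–362.

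[Re90] E. Rees, *Problems concerning embeddings of manifolds*, Adv. in Math. (China) 19 (1990), 72–79.

[Sa65] R. De Sapio, *Embedding $\pi$-manifolds*, Ann. of Math. 82 (1965), 213–224.

[Sk02] A. Skopenkov, *On the Haefliger–Hirsch–Wu invariants for embeddings and immersions*, Comment. Math. Helv. 77 (2002), 78–124.

[Sk07] A. Skopenkov, *Embedding and knotting of manifolds in Euclidean spaces*, London Math. Soc. Lecture Note Ser. 347, 248–342; arXiv:math/0604045.

[Sk07'] A. Skopenkov, *A new invariant and parametric connected sum of embeddings*, Fund. Math. 197 (2007); arXiv:math/0509621.

[St89] S. Stolz, *The level of real projective spaces*, Comment. Math. Helv. 64 (1989), 661–674.

[Th76] E. Thomas, *Embedding manifolds in Euclidean space*, Osaka J. Math. 13 (1976), 163–186.

[We67] C. Weber, *Plongements de polyèdres dans le domaine métastable*, Comment. Math. Helv. 42 (1967), 1–27.
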